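\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theor}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}
\newtheorem{corollary}[prop]{Corollary}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\epf}{\hfill $\Box$ \medskip}

\begin{document}

\title{On the bi-Lipschitz and topological classification of
quasi-ordinary hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the semigroup of an irreducible quasi-ordinary hypersurface
germ depends only on the underlying metric space, and that it determines the
germ up to ambient bi-Lipschitz homeomorphism. More generally, for reduced
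quasi-ordinary hypersurfaces of any dimension, the outer bi-Lipschitz, ambient
bi-Lipschitz and embedded topological classifications coincide. A complete
invariant is given by the normalized characteristic exponents of the
components together with their exponents of coincidence.
\end{abstract}

{\small 2020 \textit{Mathematics Subject Classification.} Primary 32S15;
Secondary 32S50, 14B05.}

\section{Introduction}

This paper extends the Lipschitz classification of plane curve singularities
to all quasi-ordinary hypersurfaces.

Two germs of hypersurfaces of $(\C^{d+1},0)$ may be compared in three ways.
They are \textit{outer bi-Lipschitz equivalent} if there is a homeomorphism
between them which is bi-Lipschitz for the Euclidean distance. They are
\textit{ambient bi-Lipschitz equivalent} if a bi-Lipschitz homeomorphism of
$(\C^{d+1},0)$ sends one onto the other. They have the same \textit{embedded
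topological type} if some homeomorphism of $(\C^{d+1},0)$ does so.

For plane curves the three relations coincide, by work of Pham and Teissier
\cite{PT}, Fernandes \cite{F}, and Neumann and Pichon \cite{NP1}. For a branch,
the semigroup is a complete invariant of each of them. For surfaces in $\C^3$
they no longer coincide: the outer Lipschitz geometry need not determine the
embedded topological type \cite{NP2}.

\medskip

A quasi-ordinary hypersurface has a finite projection whose discriminant lies
in a normal crossings divisor. When the germ is irreducible, a quasi-ordinary
polynomial $f$ defining it has characteristic exponents and a semigroup
$\Gamma(f)$. Lipman \cite{L} and Gau \cite{G} showed that the normalized
characteristic exponents classify the embedded topological type (see also Oh
\cite{O}). Gonz\'alez P\'erez \cite{GP1} deduced that $\Gamma(f)$ does so too.

The main theorem of Popescu-Pampu \cite{PP} identifies a projection
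$\Gamma'(f)$ of $\Gamma(f)$ with a semigroup built from the local algebra. It
leads to a direct proof that the normalized exponents are \textit{analytical}
invariants. Gonz\'alez P\'erez and Gonzalez-Sprinberg \cite{GG} then recovered
the whole of $\Gamma(f)$ from the local algebra, and Gonz\'alez P\'erez and
Hernando \cite{GH} recovered the exponents from a Poincar\'e series. All these
results concern irreducible germs.

On the metric side, Ban \cite{B} proved that the natural stratification of a
quasi-ordinary germ is a Whitney stratification. Parusi\'nski and P\u aunescu
\cite{PaP} proved the bi-Lipschitz triviality of families of surfaces in $\C^3$
which are Zariski equisingular for a \textit{generic} linear projection. A
quasi-ordinary projection is usually not generic.

\medskip

Here we replace the local algebra by the underlying metric space, we prove the
converse, and we remove the hypothesis of irreducibility. The
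\textit{characteristic type} of a quasi-ordinary polynomial consists of the
characteristic exponents of its factors and of their exponents of coincidence
(section \ref{basic}). In section \ref{norm} we extend Lipman's notion of
\textit{normalized} polynomial to the reducible case, and we show that every
germ has one. Our main theorem is:

\medskip
\noindent\textbf{Theorem \ref{main}} \textit{Let $\cS,\cS'$ be germs of
hypersurfaces of $(\C^{d+1},0)$, defined by normalized quasi-ordinary
polynomials $f,f'$, not necessarily irreducible. The following are equivalent:}

\textit{1) $f$ and $f'$ have the same characteristic type;}

\textit{2) $\cS$ and $\cS'$ are ambient bi-Lipschitz equivalent;}

\textit{3) $\cS$ and $\cS'$ are outer bi-Lipschitz equivalent;}

\textit{4) $\cS$ and $\cS'$ have the same embedded topological type.}
\medskip

For irreducible germs this gives:

\medskip
\noindent\textbf{Corollary \ref{semi}} \textit{Two irreducible quasi-ordinary
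hypersurface germs of the same dimension are outer bi-Lipschitz equivalent if
and only if their semigroups are isomorphic.}
\medskip

The case $d=1$ of the theorem is the result on curves recalled above. For
irreducible germs, $1)\Leftrightarrow 4)$ is the theorem of Gau and Lipman. To
our knowledge, $1)\Rightarrow 2)$ and $3)\Rightarrow 1)$ are new for $d\geq2$,
and so is $4)\Rightarrow 1)$ for reducible germs.

\medskip

To prove $1)\Rightarrow 2)$ we join $f$ to $f'$ by a family and integrate a
Lipschitz vector field, as in Mostowski's theory \cite{Mo}. The field is given
by an explicit recursion along the tree of roots (section \ref{field}). To
prove $3)\Rightarrow 1)$ and $4)\Rightarrow 1)$ we study the plane curves
transversal to the singular locus (sections \ref{curves} and \ref{sing}). The
use of such curves, and of homology to detect ramification indices, goes back
to \cite{G} and \cite{L}. The proof is completed in section \ref{proof}.

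\section{Quasi-ordinary polynomials and their characteristic type}
\label{basic}

In this section we fix the notation. The facts recalled without proof can be
found in \cite{L} and \cite{GP2}.

The coordinates of $m\in\Q^d$ are denoted by $m^1,\dots,m^d$, and vectors are
compared componentwise. The canonical basis of $\Z^d$ is $e_1,\dots,e_d$. A
\textit{fractional series} is a convergent series in
$X_1^{1/N},\dots,X_d^{1/N}$ for some $N$. It is a \textit{unit} if its constant
term is not zero. We use the same letter for a germ and a small representative.

\begin{defin}
A Weierstrass polynomial $f\in\C\{X\}[Y]$ is \textbf{quasi-ordinary} if its
discriminant is a monomial times a unit. A germ of hypersurface is
\textbf{quasi-ordinary} if, in some coordinates, it is defined by such a
polynomial.
\end{defin}

Let $f$ be quasi-ordinary of degree $n$, let $\cS=\{f=0\}$, and let
$\psi:\cS\to\C^d$ be the projection. By the Jung--Abhyankar theorem, the roots
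$(\xi_a)_{a\in R}$ of $f$ are fractional series. For $a\ne b$ one has
$$\xi_a-\xi_b=X^{\lambda_{ab}}\cdot\mathrm{unit},\qquad \lambda_{ab}\neq0 .$$
We set $\lambda_{aa}=\infty$ and also write $\lambda(a,b)$ for $\lambda_{ab}$.
For all $a,b,c$, the vectors $\lambda_{ab}$ and $\lambda_{ac}$ are comparable,
and
\begin{equation}\label{ultra}
\lambda_{bc}\geq\min(\lambda_{ab},\lambda_{ac}),\quad\mbox{with equality if }
\lambda_{ab}\neq\lambda_{ac}.
\end{equation}
So for $n\geq2$ the $\lambda_{ab}$ have a minimum. We denote its support by
$I_0$. It is the non-empty set of those $i$ such that $\lambda^i_{ab}>0$ for
all $a\neq b$.

The group $W=\Z^d$ acts on fractional series by
$g\cdot X^m=\exp(2\pi\sqrt{-1}\langle g,m\rangle)X^m$, and hence on $R$. Its
orbits $R_\alpha$ correspond to the irreducible factors $f_\alpha$ of $f$ and to
the components $\cS_\alpha$ of $\cS$. Let $n_\alpha=|R_\alpha|$. The
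\textit{characteristic exponents} $A_1(\alpha)<A_2(\alpha)<\cdots$ of $f_\alpha$
are the $\lambda_{ab}$ with $a\neq b$ in $R_\alpha$. For $a\in R_\alpha$,
\begin{equation}\label{conj}
\lambda(ga,a)=\min\{A_k(\alpha):\ \langle g,A_k(\alpha)\rangle\notin\Z\},
\qquad \min\emptyset=\infty .
\end{equation}
If $n_\alpha>1$ we write $A(\alpha)=A_1(\alpha)$. There is then
$\phi_\alpha\in\C\{X\}$ such that
\begin{equation}\label{first}
\xi_a=\phi_\alpha+X^{A(\alpha)}\cdot\mathrm{unit}\qquad(a\in R_\alpha).
\end{equation}

Let $\Lambda_{\alpha\beta}$ be the multiset of the $\lambda_{ab}$, where
$a\in R_\alpha$ is fixed and $b$ runs through $R_\beta-\{a\}$. It is totally
ordered and independent of $a$. For $\alpha\neq\beta$, its maximum
$K(\alpha,\beta)$ is the \textit{exponent of coincidence} of $f_\alpha$ and
$f_\beta$.

\begin{defin}
The \textbf{characteristic type} of $f$ is the collection of all the
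$A_k(\alpha)$ and $K(\alpha,\beta)$, up to renumbering the factors and the
variables.
\end{defin}

This is the information carried by the Eggers--Wall tree of $f$ (see
\cite{GP2}).

\begin{lemm}\label{bij}
If $f$ and $f'$ have the same characteristic type, with factors and variables
numbered accordingly, then there is a $W$-equivariant bijection $R\to R'$ which
sends each $R_\alpha$ to $R'_\alpha$ and preserves the $\lambda_{ab}$.
\end{lemm}

\pf We first choose $a_\alpha\in R_\alpha$ such that
$\lambda(a_\alpha,a_\beta)=K(\alpha,\beta)$ for all $\alpha\neq\beta$. Suppose
this done for the indices $\alpha<\beta$. Among them take $\alpha_0$ with
$K(\alpha_0,\beta)$ maximal, and choose $a_\beta$ with
$\lambda(a_{\alpha_0},a_\beta)=K(\alpha_0,\beta)$. For any other $\alpha<\beta$,
(\ref{ultra}) gives $K(\alpha,\alpha_0)\geq K(\alpha,\beta)$. A second use of
(\ref{ultra}) gives $\lambda(a_\alpha,a_\beta)\geq K(\alpha,\beta)$, which must
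be an equality.

By (\ref{ultra}) and the maximality of $K(\alpha,\beta)$, we then have
$$\lambda(ga_\alpha,a_\beta)=\min(\lambda(ga_\alpha,a_\alpha),K(\alpha,\beta)).$$
Make the same choices for $f'$. By (\ref{conj}), the map
$ga_\alpha\mapsto ga'_\alpha$ is well defined and has the required properties.
\epf

\section{The normalized polynomials}\label{norm}

In this section we single out the projections for which the characteristic type
will be an invariant of the germ.

\begin{defin}\label{defnorm}
For each $i$, let $k_i$ be the maximum of $1$ and of the integers
$\lceil 1/A^i(\alpha)\rceil$, taken over the $\alpha$ such that $n_\alpha>1$,
$A^i(\alpha)>0$ and $A(\alpha)\notin\Q e_i$. We say that $f$ is
\textbf{normalized} if no $A(\alpha)$ has the form $qe_i$ with $q<1/k_i$.
\end{defin}

For irreducible $f$, this excludes exactly the case $A_1=qe_i$ with $q<1$. Up to
the order of the variables, this is Lipman's condition.

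\medskip
\noindent\textbf{Example.} For both $(Y^2-X_1X_2)(Y^2-X_1)$ and
$(Y^2-X_1X_2)(Y^5-X_1)$ one has $k_1=2$. The first polynomial is normalized and
the second is not.

\begin{prop}\label{exist}
Among the quasi-ordinary polynomials defining a given germ, in all systems of
coordinates, those of minimal degree are normalized.
\end{prop}

\pf Suppose that some $A(\alpha)$ equals $qe_1$ with $q<1/k$, where $k=k_1$.
Then $I_0=\{1\}$. All the roots have the same restriction to $X_1=0$. It is
$W$-invariant, hence holomorphic, and we subtract it from $Y$. Now every
$\phi_\beta$ is divisible by $X_1$, and so is the root of every factor of
degree $1$.

Let $b\in R_\beta$. If $n_\beta=1$ or $A^1(\beta)\geq1/k$, then $\xi_b^k$ is
divisible by $X_1$, and we set $r_\beta=1$. Otherwise, the definition of $k$
forces $A(\beta)=q_\beta e_1$ with $q_\beta<1/k$. Then
$\xi_b=X_1^{q_\beta}\cdot$unit by (\ref{first}), and we set
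$r_\beta=kq_\beta<1$. For small $c\neq0$, we get in both cases
$$X_1+c\,\xi_b^k=X_1^{r_\beta}\cdot\mathrm{unit}.$$

Consider the projection $\psi'=(X_1+cY^k,X_2,\dots,X_d)$. The parametrization
of $\cS_\beta$ by $s_i=X_i^{1/N}$ has degree $N^d/n_\beta$. Its composition with
$\psi'$ is $(s_1^{Nr_\beta}\cdot\mathrm{unit},s_2^N,\dots,s_d^N)$. This map is
finite of degree $r_\beta N^d$, and unramified outside $s_1\cdots s_d=0$. So
$\psi'$ is finite on $\cS$, of degree $\sum r_\beta n_\beta<n$. Over
$(\C^*)^d$, the germ $\cS$ is smooth and $\psi'$ is unramified. Hence the
Weierstrass polynomial of $\cS$ in the coordinates $(\psi',Y)$ is
quasi-ordinary, of degree less than $n$. \epf

\section{A Lipschitz vector field}\label{field}

In this section we prove the following statement, in which the polynomials need
not be normalized.

\begin{prop}\label{triv}
If $f$ and $f'$ have the same characteristic type, there is a bi-Lipschitz
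homeomorphism of $(\C^{d+1},0)$ which sends each $\cS_\alpha$ onto
$\cS'_\alpha$.
\end{prop}

Identify $R'$ with $R$ by lemma \ref{bij}. Replace the roots by the series
$(1-t)\xi_a+t\xi'_a$, still denoted $\xi_a$. They are permuted by $W$, so they
define a family of hypersurfaces $\cS(t)$, with $\cS(0)=\cS$ and $\cS(1)=\cS'$.
Let $\Omega$ be the set of $t\in\C$ for which no difference $\xi_a-\xi_b$ loses
its term $X^{\lambda_{ab}}$. It contains $0$ and $1$ and has finite complement,
so it is connected.

Fix $t_0\in\Omega$. We work over a small polydisc of radii less than $1$, with
coordinates $z=(X,t)$ and center $(0,t_0)$. Fractional series may now depend
holomorphically on $t$. Let $\cT$ be the part of the total space of the family
where $X_1\cdots X_d\neq0$. It is a complex manifold. Functions of $z$ are
considered on a finite covering $X_i=s_i^N$ of the set $X_1\cdots X_d\ne0$. We
write $\partial_i$ for $\partial/\partial X_i$, and $C$ denotes various
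constants.

\begin{lemm}\label{vf}
There is a map $V=(v_1,\dots,v_d,v_0):\cT\to\C^{d+1}$, Lipschitz for the
Euclidean distance, such that the field
$\partial_t+\sum_{i\geq1} v_i\partial_i+v_0\partial_Y$ is tangent to $\cT$.
Moreover, $|v_i|\leq C|X_i|$ for $i\geq1$, and $V\to0$ as $X\to0$.
\end{lemm}

The obvious choice $v_0=\partial_t\xi_a$, $v_1=\dots=v_d=0$ is not Lipschitz in
general. For $\xi=(X_1X_2)^{1/4}(1+tX_1^{1/8})$, the derivative of
$\partial_t\xi$ along the level curves of $\xi$ has order $\varepsilon^{-3/8}$ at
$X_1=X_2=\varepsilon$.

\medskip
\pf \textbf{1) The tree of roots.} Call \textit{ball} a subset of $R$ of the
form $\{b:\lambda_{ab}\geq\lambda_{ac}\}$. The set $R$ and the singletons are
balls. By (\ref{ultra}), two balls are nested or disjoint, and $W$ permutes the
balls. Let $h(B)$ be the minimum of the $\lambda_{ab}$ on a ball $B$, and let
$\xi_B$ be the mean of the $\xi_a$ for $a\in B$. For $B\neq R$, let $B^+$ be the
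smallest ball strictly containing $B$.

If $e_iB=B$, then $\xi_B$ contains only integral powers of $X_i$. Otherwise $B$
and $e_iB$ are disjoint. The differences $\xi_a-\xi_b$ with $a\in B$ and
$b\in e_iB$ then all have the same leading term. Let $\sigma_i(B)$ be its
exponent, so that $\xi_B-e_i\xi_B=X^{\sigma_i(B)}\cdot$unit. The monomials of
this difference are exactly the monomials of $\xi_B$ whose exponent in $X_i$ is
not an integer. Therefore $\sigma_i(B)^i\notin\Z$, and
\begin{equation}\label{deriv}
\partial_i\xi_B=X^{\sigma_i(B)-e_i}\cdot\mathrm{unit}+\mbox{a fractional series}.
\end{equation}
If $e_iB^+\neq B^+$, then $e_iB\ne B$ and $\sigma_i(B)=\sigma_i(B^+)$. Whenever
$\sigma_i(B)$ is defined, $\sigma_i(B)\leq h(B^+)$.

Say that $i$ is \textit{steep} for $B$ if $e_iB\neq B$ and $\sigma_i(B)^i<1$. If
$i$ is not steep for $B$, the exponents of $X_i$ in $\xi_B$ lie in
$\{0\}\cup[1,\infty)$, so $\partial_i\xi_B$ is bounded. If $i$ is steep for
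$B^+$, it is steep for $B$. Set
$$N_B=1+\sum_{i\ \mathrm{steep}}|X^{\sigma_i(B)-e_i}|,\qquad
Q_B=1+\sum_{i\ \mathrm{steep}}|\partial_i\xi_B|^2 .$$
Then $N_B\geq N_{B^+}$. By (\ref{deriv}), the first derivatives of $\xi_B$ are
bounded by $CN_B$, and $C^{-1}N_B^2\leq Q_B\leq CN_B^2$.

Fix $B\neq R$, and write $h=h(B^+)$ and $p_B=\xi_B-\xi_{B^+}$. If $h^j=0$, then
$e_j$ fixes $B$ and $B^+$, for otherwise $0<\sigma_j(B)^j\leq h^j$. In that case
$j$ is not steep, and $\xi_B$ and $p_B$ contain only integral powers of $X_j$.

The series $p_B$ is divisible by $X^h$, being a mean of differences of roots in
$B^+$. Define $\hat h$ by $\hat h^j=1$ if $0<h^j<1$ and $j$ is not steep for
$B$, and by $\hat h^j=h^j$ otherwise. For $j$ not steep, $p_B$ has no exponent of
$X_j$ in $(0,1)$. So $p_B$ is divisible by $X^{\hat h}$. Put
$\rho_B=|X^{\hat h}|/N_B$. Then
\begin{equation}\label{rho}
\rho_B\leq|X^h|/N_B,\qquad\mbox{and}\qquad \rho_B\leq|X_j|\ \mbox{ whenever }h^j>0.
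\end{equation}
The last inequality follows from $\sigma_j(B)\leq\hat h$ if $j$ is steep, and
from $\hat h^j\geq1$ if it is not.

\medskip
\textbf{2) The construction.} For every ball $B$ we define a function
$V_B=(v_{1,B},\dots,v_{d,B},v_{0,B})$ of $z$ such that
\begin{equation}\label{tang}
v_{0,B}=\partial_t\xi_B+\sum_{i\geq1}v_{i,B}\,\partial_i\xi_B .
\end{equation}
Start with $V_R=(0,\dots,0,\partial_t\xi_R)$, which is holomorphic and vanishes
for $X=0$. For $B\neq R$, set
$$\epsilon_B=\partial_tp_B+\sum_{i\geq1}v_{i,B^+}\,\partial_ip_B ,\qquad
V_B=V_{B^+}+w_B,$$
where the components of $w_B$ are
$$w_0=\frac{\epsilon_B}{Q_B},\qquad
w_i=-\frac{\epsilon_B\,\overline{\partial_i\xi_B}}{Q_B}\ \ (i\mbox{ steep for }B),
\qquad w_i=0\ \ (\mbox{otherwise}).$$
Since $w_0-\sum_{i\geq1}w_i\partial_i\xi_B=\epsilon_B$, relation (\ref{tang})
passes from $B^+$ to $B$. The construction is $W$-equivariant. Hence the
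functions $V_a:=V_{\{a\}}$ define a smooth map $V$ on $\cT$, by
$V(z,\xi_a(z))=V_a(z)$. By (\ref{tang}), the associated field is tangent to
$\cT$.

\medskip
\textbf{3) Estimates along one sheet.} With $B\neq R$ and $h=h(B^+)$ as above,
let $\mathcal{D}_B$ consist of the following derivations and their complex
conjugates: $\partial_t$, the $\partial_j$ with $h^j=0$, and the $X_j\partial_j$
with $h^j>0$. For a positive function $\omega$, write $\varphi=O_B(\omega)$ if
$$|\varphi|+\sum_{D\in\mathcal{D}_B}|D\varphi|\leq C\omega .$$
We use the following rules.
\begin{itemize}
\item These estimates may be added, multiplied and conjugated. If
$\varphi=O_B(\omega)$ and $|\varphi|\geq\omega/C$, then
$1/\varphi=O_B(1/\omega)$.
\item If $m\in\Q^d$ has its support in that of $h$, then $X^m=O_B(|X^m|)$.
\item A fractional series is $O_B(1)$ if it contains only integral powers of the
$X_j$ with $h^j=0$.
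\item If $B^+\neq R$, then $O_{B^+}(\omega)$ implies $O_B(\omega)$, because
heights increase as balls shrink.
\end{itemize}

We claim that
\begin{equation}\label{est}
w_B=O_B(\rho_B),\qquad v_{i,B}/X_i=O_B(1)\quad(i\geq1).
\end{equation}
By induction, $v_{i,B^+}/X_i=O_B(1)$; this function is zero if $B^+=R$. The
series $\partial_tp_B$ and $X_i\partial_ip_B$ are $O_B(|X^{\hat h}|)$. Therefore
$\epsilon_B=O_B(|X^{\hat h}|)$. For $i$ steep, the support of
$\sigma_i(B)-e_i$ lies in that of $h$, so (\ref{deriv}) gives
$\partial_i\xi_B=O_B(N_B)$. It follows that $1/Q_B=O_B(N_B^{-2})$, and then that
$w_B=O_B(\rho_B)$. Finally, for $i$ steep we have $h^i>0$, so
$w_i/X_i=O_B(\rho_B/|X_i|)=O_B(1)$ by (\ref{rho}). This proves the claim.

By (\ref{est}) and (\ref{rho}), all the first partial derivatives of $w_B$ with
respect to $z$ and $\bar z$ are bounded. The same is then true of $V_a$. We also
get $|v_i|\leq C|X_i|$, and $V\to0$ as $X\to0$.

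\medskip
\textbf{4) Estimates between two sheets.} Let $P=(z,\xi_a(z))$ and
$P'=(z',\xi_b(z'))$ be points of $\cT$, and let $\ell=|z-z'|$. By density we may
assume that the segment $[z,z']$ avoids the hyperplanes $X_i=0$. We continue the
roots along it. By step 3, $|V_a(z)-V_a(z')|\leq C\ell$. This settles the case
$a=b$.

Suppose $a\neq b$. Let $E$ be the smallest ball containing $a$ and $b$, and let
$\lambda=h(E)=\lambda_{ab}$. Let $\rho$ be the minimum of $|X^\lambda|/N_E$ and
of the $|X_j|$ with $\lambda^j>0$. By (\ref{rho}), $\rho_B\leq\rho$ for every
ball $B\subsetneq E$. Summing the $w_B$ along the two chains of balls from $E$
to $\{a\}$ and to $\{b\}$, we get $|V_a(z')-V_b(z')|\leq C\rho(z')$. It remains
to prove that
\begin{equation}\label{sep}
\rho(z')\leq C|P-P'| .
\end{equation}

Let $\eta>0$ be a small constant. If $\ell\geq\eta\rho(z')$, then (\ref{sep})
holds. Otherwise, each $X_j$ with $\lambda^j>0$ satisfies $|X_j/X'_j-1|\leq\eta$
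along the segment. The function $N_E$ involves only these variables. So
$N_E\leq CN_E(z')$ along the segment, and
$$|\xi_E(z)-\xi_E(z')|\leq CN_E(z')\,\ell\leq C\eta\,|X'^{\lambda}| ,\qquad
|X^\lambda/X'^\lambda-1|\leq C\eta.$$
Write $\xi_a=\xi_E+X^\lambda u_a$ and $\xi_b=\xi_E+X^\lambda u_b$. The fractional
series $u_a$ and $u_b$ have different values at the center of the polydisc. If
the polydisc is small, there is $c>0$ with $|u_a(z)-u_b(z')|\geq c$ for all
$z,z'$. Hence
$$|\xi_a(z)-\xi_b(z')|\geq(c-C\eta)\,|X'^\lambda|\geq\tfrac c2\,\rho(z')$$
for $\eta$ small enough. This proves (\ref{sep}). \epf

\noindent\textbf{Proof of proposition \ref{triv}:} Extend the real coordinates
of $V$ to Lipschitz functions on $\C^{d+1}\times\C$, by McShane's theorem. The
extension vanishes at the points $(0,t)$ with $t$ near $t_0$. For small
$\tau\in\C$, consider the equation
$$\dot p=\tau V(p,t_0+s\tau),\qquad 0\leq s\leq1 .$$
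By Gronwall's lemma, its flow from $s=0$ to $s=1$ is a bi-Lipschitz
homeomorphism fixing $0$.

A trajectory starting in $\cT$ near the origin stays in $\cT$. Indeed, the field
is tangent to $\cT$, and $|v_i|\leq C|X_i|$ prevents it from reaching $X_i=0$.
The same holds in reverse time. Taking closures, we see that the flow sends each
$\cS_\alpha(t_0)$ onto $\cS_\alpha(t_0+\tau)$. We conclude by the connectedness
of $\Omega$. \epf

\section{Some results on plane curves}\label{curves}

A bijection between the branches of two reduced plane curve germs is an
\textit{equisingularity} if it preserves generic characteristic exponents and
intersection numbers. For a branch $\gamma$, let $\mu(\gamma)$ be its
multiplicity and $b(\gamma)$ its first generic characteristic exponent, with
$b(\gamma)=\infty$ if $\gamma$ is smooth. Put
$$\kappa(\gamma,\gamma')=\frac{(\gamma\cdot\gamma')}{\mu(\gamma)\mu(\gamma')},
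\qquad\kappa(\gamma,\gamma)=\infty.$$
We need three classical facts (see \cite{W}, \cite{GGP}, and \cite{Pl} for the
second one).

\begin{description}
\item[(C1)] Suppose that $L=\{x=0\}$ is not a branch of the curve $C$. Fix a
Puiseux root $\eta(x)$ of a branch $\gamma$. The multiset of the orders of
$\eta-\eta'$, where $\eta'$ runs through the roots of a branch $\gamma'$, is
determined by the equisingularity type of $C$ and the intersection numbers of
$L$ with its branches.
\item[(C2)] Among the three values of $\kappa$ on the pairs of a triple of
branches, the two smallest are equal.
\item[(C3)] If $L\neq\gamma$ is smooth, then $\kappa(L,\gamma)$ is either an
integer smaller than $b(\gamma)$, or is equal to $b(\gamma)$.
\end{description}

\begin{lemm}\label{line}
Let $k\geq1$ be an integer and $L$ a smooth branch. Suppose that
$\kappa(L,\gamma)\leq k$ for every branch $\gamma$ of $C$, and that
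$\kappa(L,\gamma_0)>k-1$ for a branch $\gamma_0$ of $C$. Then
$$\kappa(L,\gamma)=\begin{cases}\kappa(\gamma_0,\gamma)&\mbox{if }
\kappa(\gamma_0,\gamma)\leq k-1,\\ \min(k,b(\gamma))&\mbox{otherwise.}\end{cases}$$
\end{lemm}

\pf The first case follows from (C2). In the second, (C2) gives
$k-1<\kappa(L,\gamma)\leq k$. By (C3), either $\kappa(L,\gamma)=b(\gamma)\leq k$,
or $\kappa(L,\gamma)=k<b(\gamma)$. \epf

Call a homeomorphism between hypersurface germs \textit{admissible} if it is
outer bi-Lipschitz, or if it extends to a homeomorphism of the ambient germs. We
use two known results about homeomorphisms.

\begin{description}
\item[(H1)] A homeomorphism between germs of reduced complex spaces sends
irreducible components onto irreducible components of the same dimension
\cite[Lemma A8]{GL}.
\item[(H2)] An admissible homeomorphism sends smooth points to smooth points, and
singular points to singular points. This is due to Sampaio \cite{S} in the
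metric case, and to A'Campo \cite{AC} and L\^e \cite{Le} in the embedded case.
\end{description}

The next statement is well known in the embedded case. In the metric case, we
adapt the method of counting components in small balls from \cite{NP1}.

\begin{prop}\label{cancel}
Let $C,C'$ be singular reduced plane curve germs, and let
$\Phi:(C\times\C^l,0)\to(C'\times\C^l,0)$ be admissible. Then the bijection of
branches induced by $\Phi$ is an equisingularity.
\end{prop}

\pf Suppose that $\Phi$ extends to the ambient germs. For every union $D$ of
branches, it preserves the local fundamental group of the complement of
$D\times\C^l$. This is the group $G$ of the link of $D$. If $D$ is a branch, $G$
determines the Alexander polynomial, and hence the characteristic exponents
\cite{Z}. If $D$ has two branches, $[G,G]/[G,[G,G]]$ is cyclic of order their
linking number \cite{Mi}, which is their intersection number.

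Suppose now that $\Phi$ is bi-Lipschitz with constant $M$. Choose coordinates
$(x,y)$ with $x=0$ transversal to $C$, and do the same for $C'$. Let
$\gamma,\gamma_1$ be branches of $C$, possibly equal, and let $\eta$ be a root of
$\gamma$. For irrational $e>1$, let $\nu_{\gamma\gamma_1}(e)$ be the number of
roots $\eta_1$ of $\gamma_1$ with $\mathrm{ord}(\eta-\eta_1)>e$. These functions
determine the equisingularity type. Indeed, the jumps of $\nu_{\gamma\gamma}$ are
the characteristic exponents of $\gamma$, and for $\gamma\neq\gamma_1$,
$$(\gamma\cdot\gamma_1)=\mu(\gamma)\Bigl(\mu(\gamma_1)+
\int_1^\infty\nu_{\gamma\gamma_1}(e)\,de\Bigr).$$

Let $P\in\gamma\times\C^l$ be at distance $\tau>0$ from $0\times\C^l$. Let
$\mathcal{N}(P,r,r_1)$ be the number of connected components of
$(\gamma_1\times\C^l)\cap B(P,r_1)$ which meet $B(P,r)$. We claim that there is
$M_0$, depending only on $C$, such that
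\begin{equation}\label{count}
\mathcal{N}(P,r,r_1)=\nu_{\gamma\gamma_1}(e)
\end{equation}
when $r$ and $r_1$ are comparable to $\tau^e$, $r_1\geq M_0r$, and $\tau$ is
small.

Over the disc $|x-x(P)|\leq r_1$, which avoids $0$, the set
$\gamma_1\times\C^l$ is a disjoint union of graphs of roots, with uniformly
bounded slopes. Say that $P$ lies on the graph of $\eta$. The graphs with
$\mathrm{ord}(\eta-\eta_1)<e$ miss $B(P,r_1)$. The others pass at distance
$o(\tau^e)$ from $P$. Two points of one graph lying in $B(P,r)$ are joined, by
the lift of a segment, inside $B(P,M_0r)$. This proves (\ref{count}).

By (H2), $\Phi$ preserves $0\times\C^l$. So the distance from $\Phi(P)$ to this
subspace is comparable to $\tau$. Let $\mathcal{N}'$ be the analogous count for
the images of the branches. The bi-Lipschitz property gives
$$\mathcal{N}(P,r,r_1)\leq\mathcal{N}'(\Phi(P),Mr,r_1/M).$$
Take $M_0$ valid for both curves, $r=\tau^e$ and $r_1=M^2M_0r$, and let $P$ tend
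to $0$. We get $\nu\leq\nu'$ for corresponding branches. Equality follows by
symmetry. \epf

\section{The singular locus and its transversal curves}\label{sing}

We return to a quasi-ordinary germ $\cS$, with $n\geq2$. Put
$\cZ_i=\cS\cap\{X_i=0\}$ and $\cZ_i^\alpha=\cZ_i\cap\cS_\alpha$. Each
$\cZ_i^\alpha$ is irreducible, being the image of a hyperplane under the
parametrization of $\cS_\alpha$. We call it a \textit{singular divisor} if it is
contained in $\mathrm{Sing}(\cS)$. The singular divisors are exactly the
components of $\mathrm{Sing}(\cS)$ of codimension $1$ in $\cS$. If $i\in I_0$,
then $\cZ_i$ maps isomorphically onto $\{X_i=0\}$ and lies in every $\cS_\alpha$.

For $I\subset\{1,\dots,d\}$, write $a\sim_Ib$ if $a=b$ or if $\lambda_{ab}^i>0$
for some $i\in I$. For $P\in\cS$, let $I(P)=\{i:X_i(P)=0\}$. The germ $(\cS,P)$ is
again quasi-ordinary. Its roots are indexed by a class of $\sim_{I(P)}$. Their
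differences have the exponents $\lambda_{ab}$, with the coordinates outside
$I(P)$ replaced by $0$. Its irreducible components, the \textit{local branches}
at $P$, correspond to the orbits of $\langle e_i:i\in I(P)\rangle$ in that class.

The \textit{slice} at $P$ is obtained by freezing the $X_j$, $j\notin I(P)$, at
their values at $P$. Its product with $\C^{d-|I(P)|}$ has the same characteristic
type as $(\cS,P)$. So proposition \ref{triv} gives:

\begin{corollary}\label{prod}
The germ $(\cS,P)$ is ambient bi-Lipschitz equivalent to the product of its slice
by $\C^{d-|I(P)|}$, compatibly with local branches.
\end{corollary}

A point $P\in\cZ_i^\alpha$ is \textit{generic} if $I(P)=\{i\}$. The slice at such
a point is the \textit{transversal curve} $C$ of $\cZ_i^\alpha$. By corollary
\ref{prod} and (H2), it is singular exactly when $\cZ_i^\alpha$ is a singular
divisor. Its Puiseux roots with respect to $X_i$ are indexed by a class of
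$\sim_i$, and their differences have orders $\lambda^i_{ab}$. Let $L$ be the line
$X_i=0$ in the plane of $C$. For a branch $\gamma$ of $C$ contained in
$\cS_\beta$, the number $(L\cdot\gamma)$ is the cardinal $m_i(\beta)$ of the
$e_i$-orbits in $R_\beta$.

If $\cZ_i^\alpha$ is not a singular divisor, $C$ is a smooth branch. In that case,
for $a\in R_\alpha$:
\begin{equation}\label{invis}
\begin{array}{c}
\mbox{the $\sim_i$-class of $a$ is its $e_i$-orbit, and}\\
\lambda^i_{ab}=1/m_i(\alpha)\mbox{ for every }b\neq a\mbox{ in this class.}
\end{array}
\end{equation}

\begin{lemm}\label{alt}
One of the following holds.

1) $\cZ_i$ is a singular divisor for some $i\in I_0$.

2) There is no singular divisor, $f$ is irreducible, and it has a single
characteristic exponent, whose non-zero coordinates all equal $1/n$.
\end{lemm}

\pf Suppose that 1) fails. By (\ref{invis}), for each $i\in I_0$ the set $R$ is
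one $e_i$-orbit, and $\lambda^i_{ab}=1/n$ for all $a\neq b$. So $f$ is irreducible
and $A_1^i=1/n$. By (\ref{conj}), every $\lambda_{ab}$ with $a\ne b$ equals $A_1$,
whose support is therefore $I_0$. For $j\notin I_0$, the classes of $\sim_j$ are
singletons, so $\cZ_j$ is not a singular divisor. \epf

We now make two homological computations, in the spirit of \cite{L}. As
representative of $\cS_\alpha$ we take the part lying over a small polydisc. It is
the quotient of a polydisc with coordinates $s_i=X_i^{1/N}$ by the following
relation: $s$ is identified with $gs$ when $ga=a$, or when $X^{\lambda(ga,a)}$
vanishes at $s$. Multiplying some of the $s_i$ by a number in $[0,1]$ respects
this relation. Two things follow. The homology groups below do not depend on the
polydisc, so they are invariants of germs. Also, $\cS_\alpha-\cZ_i^\alpha$
deformation retracts onto its part lying over the punctured $X_i$-axis.

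That part is a connected covering of a punctured disc. Its degree
$\delta_i(\alpha)$ is the number of distinct restrictions to the axis of the roots
of $f_\alpha$. Thus
\begin{equation}\label{h1}
X_i\mbox{ identifies }H_1(\cS_\alpha-\cZ_i^\alpha)\mbox{ with }
\delta_i(\alpha)\Z\subset\Z=H_1(\C^*).
\end{equation}
Note that $\delta_i(\alpha)=1$ unless $n_\alpha>1$ and $A(\alpha)\in\Q e_i$.

Let $\cZ$ be a singular divisor over $X_i=0$, with transversal curve $C$ at a
generic point $P$. A branch $\gamma\subset\cS_\alpha$ of $C$ corresponds to a local
branch $T$ at $P$. Let $\iota(\gamma)$ be the index of the image of the local
group $H_1(T-\cZ)$ in $H_1(\cS_\alpha-\cZ)$. The definition is topological. By
(\ref{h1}), applied to $\cS_\alpha$ and to $T$,
\begin{equation}\label{iota}
\iota(\gamma)=(L\cdot\gamma)/\delta_i(\alpha).
\end{equation}

\begin{lemm}\label{recover}
If $f$ is normalized, the numbers $(L\cdot\gamma)$ are determined by the
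equisingularity type of $C$ and the numbers $\iota(\gamma)$.
\end{lemm}

\pf Choose $\gamma_0$ maximizing $\iota(\gamma)/\mu(\gamma)$, and set
$k=\lceil\iota(\gamma_0)/\mu(\gamma_0)\rceil$. By (\ref{iota}),
$\kappa(L,\gamma_0)>k-1$. By lemma \ref{line}, it is enough to show that
$\kappa(L,\gamma)\leq k$ for every branch $\gamma$.

Let $\gamma\subset\cS_\alpha$. If $\delta_i(\alpha)=1$, then
$\kappa(L,\gamma)=\iota(\gamma)/\mu(\gamma)\leq k$. Otherwise $A(\alpha)=qe_i$, so
$I_0=\{i\}$, and every $\cS_\beta$ contains a branch $\gamma'$ of $C$. If
$n_\beta>1$, formula (\ref{first}) gives
$$\kappa(L,\gamma')=\max(1,1/A^i(\beta)).$$
When $A(\beta)\notin\Q e_i$, this number equals $\iota(\gamma')/\mu(\gamma')$.
Hence $k\geq k_i$, in the notation of definition \ref{defnorm}. Since $f$ is
normalized, $\kappa(L,\gamma)=\max(1,1/q)\leq k_i\leq k$. \epf

\begin{lemm}\label{lochom}
Suppose that $1\in I_0$, $i\neq1$ and $I(P)=\{1,i\}$. Let $T$ be a local branch at
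$P$, corresponding to an orbit $O$ of $\langle e_1,e_i\rangle$. Then
$H_{2d-2}(T,T-P)$ is finite, and its order is the cardinal of a class of $\sim_i$
in $O$.
\end{lemm}

\pf By corollary \ref{prod}, $T$ is homeomorphic to $T_0\times\C^{d-2}$, where the
slice $T_0$ is an irreducible quasi-ordinary surface. As $T_0$ is contractible,
our group is $H_1(T_0-P)$. Cover $T_0-P$ by the open sets $\{X_1\neq0\}$ and
$\{X_i\neq0\}$. Let $\delta$ be the number of classes of $\sim_i$ in $O$. By
(\ref{h1}), the groups $H_1$ of the two open sets are $\delta\Z$ and $\Z$; for the
second we use $1\in I_0$. Their intersection is a connected covering, of degree
$|O|$, of a product of two punctured discs. So its $H_1$ is a sublattice of index
$|O|$ in $\Z^2$. By the Mayer--Vietoris sequence, $H_1(T_0-P)$ is isomorphic to
the quotient of $\delta\Z\oplus\Z$ by this sublattice. Its order is $|O|/\delta$.
\epf

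\section{The main results}\label{results}

By proposition \ref{exist}, the following theorem applies to all quasi-ordinary
hypersurface germs.

\begin{theor}\label{main}
Let $\cS,\cS'$ be germs of hypersurfaces of $(\C^{d+1},0)$, defined by normalized
quasi-ordinary polynomials $f,f'$, not necessarily irreducible. The following are
equivalent:

1) $f$ and $f'$ have the same characteristic type;

2) $\cS$ and $\cS'$ are ambient bi-Lipschitz equivalent;

3) $\cS$ and $\cS'$ are outer bi-Lipschitz equivalent;

4) $\cS$ and $\cS'$ have the same embedded topological type.
\end{theor}

The proof is given in the next section. The theorem shows in particular that all
the normalized polynomials of a given germ have the same characteristic type.

For irreducible germs of a given dimension, the isomorphism class of $\Gamma(f)$
is a complete invariant of the embedded topological type \cite{GP1}. Hence:

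\begin{corollary}\label{semi}
Two irreducible quasi-ordinary hypersurface germs of the same dimension are outer
bi-Lipschitz equivalent if and only if their semigroups are isomorphic. They are
then ambient bi-Lipschitz equivalent.
\end{corollary}

The reduced semigroup of \cite{PP} can be computed from the normalized
characteristic exponents, so it is an outer Lipschitz invariant as well.

By (\ref{first}), the multiplicity of $\cS_\alpha$ is
$n_\alpha\min(1,\sum_iA^i(\alpha))$ when $n_\alpha>1$. It therefore depends only on
the characteristic type, and we get:

\begin{corollary}
Outer bi-Lipschitz equivalent quasi-ordinary hypersurface germs have the same
multiplicity.
\end{corollary}

For the corresponding question about arbitrary germs, see the survey \cite{FS}.

\section{Proof of the theorem \ref{main}}\label{proof}

Proposition \ref{triv} gives $1)\Rightarrow2)$, and 2) implies 3) and 4). So let
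$\Phi:\cS\to\cS'$ be an admissible homeomorphism. We must show that $f$ and $f'$
have the same characteristic type. Primes denote the objects attached to $f'$.

By (H1), we may number the components so that $\Phi(\cS_\alpha)=\cS'_\alpha$. By
(H1) and (H2), $\Phi$ matches the components of the singular loci, and in
particular the singular divisors. Non-generic points form closed nowhere dense
subsets of these components. We may therefore always choose points $P$, arbitrarily
close to $0$, such that both $P$ and $\Phi(P)$ are generic.

\medskip
\textbf{1) The case without singular divisors.} Either $n=1$ and $\cS$ is smooth,
or we are in case 2) of lemma \ref{alt}. In that case put $c=|I_0|$. As $f$ is
normalized, $c\geq2$. By \cite[Theorem 7.3]{L}, the components of
$\mathrm{Sing}(\cS)$ are the $\binom c2$ sets $\cZ_i\cap\cZ_j$ with $i\neq j$ in
$I_0$. By lemma \ref{lochom}, the group $H_{2d-2}(\cS,\cS-P)$ has order $n$ at a
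generic point $P$ of any of them. The same description applies to $\cS'$. So either
both degrees are $1$, or $c=c'$ and $n=n'$. The types agree.

\medskip
From now on, we suppose that there are singular divisors. Let
$\Lambda^i_{\alpha\beta}$ be the multiset of the \textit{positive} $i$-th
coordinates of the elements of $\Lambda_{\alpha\beta}$.

\medskip
\textbf{2) The singular divisors.} Let $\cZ$ be a singular divisor over $X_i=0$, and
suppose that $\Phi(\cZ)$ lies over $X_{i'}=0$. Let $C,C'$ be the transversal curves
at generic points $P,\Phi(P)$. By corollary \ref{prod} and proposition
\ref{cancel}, $\Phi$ induces an equisingularity $\gamma\mapsto\gamma'$ from $C$ to
$C'$. It sends the branches contained in $\cS_\beta$ to those contained in
$\cS'_\beta$. For $P$ close enough to $0$, it also preserves the indices $\iota$.
Lemma \ref{recover} then gives
\begin{equation}\label{ram}
(L\cdot\gamma)=(L'\cdot\gamma')\quad\mbox{for all }\gamma .
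\end{equation}
By (C1), it follows that
\begin{equation}\label{lam}
\Lambda^i_{\alpha\beta}=\Lambda'^{\,i'}_{\alpha\beta}\quad\mbox{for all $\beta$ and
all $\alpha$ such that }\cZ\subset\cS_\alpha .
\end{equation}

\medskip
\textbf{3) The degrees.} The sum $\sum_\gamma(L\cdot\gamma)$ is the cardinal of a
class of $\sim_i$. It is at most $n$, with equality exactly when $i\in I_0$. By
lemma \ref{alt}, equality occurs for some singular divisor, and likewise for
$\cS'$. So (\ref{ram}) gives $n=n'$. After renumbering the variables, we may assume
that $1\in I_0$, that $1\in I'_0$, and that $\cZ_1$ is a singular divisor with
$\Phi(\cZ_1)=\cZ'_1$. Summing (\ref{ram}) over the branches along $\cZ_1$ contained
in $\cS_\alpha$, we get $n_\alpha=n'_\alpha$. By (\ref{lam}),
$\Lambda^1_{\alpha\beta}=\Lambda'^{\,1}_{\alpha\beta}$ for all $\alpha,\beta$.

\medskip
\textbf{4) The other variables.} Let $J$ be the set of $i\neq1$ such that
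$\lambda^i_{ab}>0$ for some $a\neq b$. Let $F$ be the set of points $P\in\cZ_1$ with
at least one of the following properties: $P$ lies on another singular divisor, or
some local branch at $P$ is not a topological manifold at $P$. Then $\Phi(F)=F'$.
We claim that
\begin{equation}\label{F}
\overline F=\bigcup_{i\in J}(\cZ_1\cap\cZ_i).
\end{equation}

Suppose that $P\in\cZ_1$ and $I(P)\cap J=\emptyset$. Then $P$ lies on no other
singular divisor. The characteristic exponents of $(\cS,P)$ involve only $X_1$. By
proposition \ref{triv}, each local branch is homeomorphic to the product of a plane
branch by $\C^{d-1}$, which is a topological manifold. So $P\notin F$.

Suppose now that $I(P)=\{1,i\}$ with $i\in J$. Choose $a\neq b$ with
$\lambda^i_{ab}>0$, and let $a\in R_\alpha$. If $\cZ_i^\alpha$ is a singular
divisor, then $P\in F$, since $\cZ_i^\alpha$ contains $\cZ_1\cap\cZ_i$. If it is
not, then $m_i(\alpha)>1$ by (\ref{invis}). By lemma \ref{lochom}, the local
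branches of $\cS_\alpha$ at $P$ then have non-zero local homology in degree $2d-2$.
Again $P\in F$. This proves (\ref{F}).

The sets $\cZ_1\cap\cZ_i$ are smooth and pairwise distinct. By (H1) and (\ref{F}),
we may renumber $X_2,\dots,X_d$ so that $J=J'$ and
$$\Phi(\cZ_1\cap\cZ_i)=\cZ'_1\cap\cZ'_i\qquad(i\in J).$$

\medskip
\textbf{5) The other coordinates of the exponents.} Fix $i\in J$ and $\alpha$. Apart
from $\cZ_1$, the only possible singular divisor which lies in $\cS_\alpha$ and
contains $\cZ_1\cap\cZ_i$ is $\cZ_i^\alpha$. So $\cZ_i^\alpha$ is a singular divisor
if and only if $\cZ'^{\,\alpha}_i$ is one, and $\Phi$ then matches them. In that
case (\ref{lam}) gives $\Lambda^i_{\alpha\beta}=\Lambda'^{\,i}_{\alpha\beta}$ for
all $\beta$.

Suppose that neither is a singular divisor. Choose $P$ with
$I(P)=I(\Phi(P))=\{1,i\}$, and a local branch $T$ of $\cS_\alpha$ at $P$. By
(\ref{invis}) and lemma \ref{lochom}, $m_i(\alpha)$ is the order of
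$H_{2d-2}(T,T-P)$. Hence $m_i(\alpha)=m'_i(\alpha)=:m$. By (\ref{invis}),
$\Lambda^i_{\alpha\alpha}$ consists of $m-1$ copies of $1/m$, and
$\Lambda^i_{\alpha\beta}$ is empty for $\beta\neq\alpha$. The same holds for $f'$.

For $i\notin J\cup\{1\}$, all these multisets are empty. We have thus shown that
$\Lambda^i_{\alpha\beta}=\Lambda'^{\,i}_{\alpha\beta}$ for all $i,\alpha,\beta$.

\medskip
\textbf{6) Conclusion.} The multiset $\Lambda_{\alpha\beta}$ has $n_\beta$ elements
if $\alpha\neq\beta$, and $n_\beta-1$ elements otherwise. Completing
$\Lambda^i_{\alpha\beta}$ with zeros gives all its $i$-th coordinates. Since
$\Lambda_{\alpha\beta}$ is totally ordered, it is recovered by arranging each
coordinate in increasing order. Therefore
$\Lambda_{\alpha\beta}=\Lambda'_{\alpha\beta}$ for all $\alpha,\beta$. These
multisets determine the characteristic exponents and the exponents of coincidence.
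\epf

\section{Comparison with the case of curves}

For $d=1$, the sheets of a curve have bounded slopes over a transversal projection.
No variable is then steep, and the field of section \ref{field} reduces to the
vertical field $\partial_t+(\partial_t\xi)\partial_Y$. For $d\geq2$, normalization
does not remove the steep variables, as the germ $Y^2=X_1X_2$ shows. The horizontal
components of $V$ are needed to deal with them.

As for curves, the outer metric cannot be replaced by the inner one in theorem
\ref{main}. Indeed, every plane branch is inner bi-Lipschitz equivalent to a disc,
and taking products with $\C^{d-1}$ gives examples in all dimensions.

The homeomorphisms in conditions 3) and 4) are not assumed to be subanalytic. Those
we construct are flows of Lipschitz vector fields. We do not claim that they are
subanalytic, although subanalytic ones are known to exist for curves.

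\end{document}
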